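# Fair bandwidth sharing with general document sizes: stability and heavy-traffic insensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kang, Kelly, Lee and Williams found a product-form heavy-traffic approximation for proportionally fair bandwidth sharing. They conjectured that it holds for general document size distributions. It was previously known only for a class of phase-type distributions. We prove it for all size distributions with finite variance. The stationary laws of the networks themselves converge, together with their means. We also identify the insensitive limit for arbitrary topologies, with no rank or local traffic assumption, and obtain a stationary diffusion limit for arbitrary weights. Along the way we prove the stability conjecture for this model: every subcritical weighted $\alpha$-fair network is positive Harris recurrent, assuming of the sizes only that they have finite means.

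## 1. Model and results

We use the flow-level model of Massoulié and Roberts [15]. There are $I$ routes and $J$ resources. The network is described by a nonnegative $J\times I$ matrix $A$ with no zero column and a capacity vector $C\in(0,\infty)^J$. A prime denotes transposition and $|\cdot|$ is the $\ell^1$ norm.

Documents arrive on route $i$ in a renewal process whose interarrival time $\xi_i>0$ has finite mean $1/\nu_i$. Their sizes are i.i.d. copies of a variable $S_i>0$ with finite mean. All these variables are independent. Put $\rho_i=\nu_i\mathbb ES_i$ and $\bar G_i(x)=\mathbb P(S_i>x)$.

Let $N_i(t)$ be the number of documents on route $i$. When $N=n$, route $i$ receives bandwidth $\Lambda_i(n)$, shared equally among its documents. The weighted $\alpha$-fair allocation [16], with $\alpha\in(0,\infty)$ and weights $\kappa_i>0$, maximizes
$$\sum_{i:n_i>0}\kappa_in_i^\alpha\frac{\Lambda_i^{1-\alpha}}{1-\alpha}\qquad\Big(\text{or }\sum_{i:n_i>0}\kappa_in_i\log\Lambda_i\text{ if }\alpha=1\Big)$$
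subject to $\Lambda\ge0$ and $A\Lambda\le C$, with $\Lambda_i=0$ when $n_i=0$. The case $\alpha=1$, $\kappa\equiv1$ is *proportional fairness*.

By the Kuhn–Tucker conditions there is a *price vector* $p\in\mathbb R_+^J$ with
$$\kappa_in_i^\alpha=\Lambda_i^\alpha\,(A'p)_i\quad\text{for all }i,\qquad p\cdot(C-A\Lambda)=0.\tag{1}$$
Fix one such $p(n)$ for each $n$. When $\alpha=1$, summing (1) over $i$ gives
$$C\cdot p=\sum_i\kappa_in_i.\tag{2}$$

The Markov state consists of the residual sizes of the documents present and the times $u_i$ until the next arrivals. A law is *spread out* if some convolution power of it has an absolutely continuous component.

**Theorem 1 (stability).** Suppose $A\rho<C$.

**(a)** Let $\alpha$ and $\kappa$ be arbitrary, and let the interarrival laws be unbounded and spread out, as they are for Poisson arrivals. Then the network is positive Harris recurrent, and $\mathbb E|N|^\alpha<\infty$ in steady state.

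**(b)** If arrivals are Poisson, $\alpha=1$ and $A\rho\le(1-\varepsilon)C$ with $\varepsilon>0$, then in steady state, whatever the size distributions,
$$\mathbb E\sum_i\kappa_iN_i\le\frac{\log(1+1/\varepsilon)}{\varepsilon}\sum_i\kappa_i .$$

### Heavy traffic

Let $\alpha=1$ and fix size distributions with $\mathbb ES_i^2<\infty$. Consider a sequence $\varepsilon\to0$ and Poisson arrivals with rates $\nu^\varepsilon\to\nu\in(0,\infty)^I$, giving loads $\rho^\varepsilon\to\rho$. Assume that $A\rho\le C$, that the set of bottlenecks $\mathcal J=\{j:(A\rho)_j=C_j\}$ is nonempty, and that
$$\varepsilon^{-1}(C-A\rho^\varepsilon)_j\to\delta_j\in(0,\infty)\qquad(j\in\mathcal J).$$
By Theorem 1, for small $\varepsilon$ there is a stationary flow count process $N^\varepsilon$.

Define the cone of route prices and its span:
$$\mathcal Y=\{A'q:\ q\ge0,\ q_j=0\text{ for }j\notin\mathcal J\},\qquad\mathcal E=\operatorname{span}\mathcal Y.$$
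For $q$ supported on $\mathcal J$ we have $\delta\cdot q=\lim\varepsilon^{-1}(\rho-\rho^\varepsilon)\cdot A'q$. Hence $\ell(A'q)=\delta\cdot q$ defines a linear form $\ell$ on $\mathcal E$.

**Theorem 2 (insensitivity and product form).** Under proportional fairness,
$$\varepsilon N^\varepsilon(0)\Rightarrow(\rho_iY_i)_{i\le I},\qquad\varepsilon\,\mathbb EN_i^\varepsilon(0)\to\rho_i\mathbb EY_i,$$
where $Y$ has density proportional to $e^{-\ell(y)}\mathbf 1_{\mathcal Y}(y)$ with respect to Lebesgue measure on $\mathcal E$. The limit therefore depends on the size distributions only through their means.

In particular, if the bottleneck rows of $A$ are linearly independent, then
$$\varepsilon N^\varepsilon(0)\Rightarrow\Big(\rho_i\sum_{j\in\mathcal J}A_{ji}Q_j\Big)_{i\le I},$$
where the $Q_j$ are independent exponential variables with rates $\delta_j$.

For example, let $\nu^\varepsilon=(1-\varepsilon)\nu$, with $A$ arbitrary. Then $\ell(y)=\rho\cdot y$, so $\varepsilon|N^\varepsilon(0)|$ converges to a Gamma variable whose shape and mean equal the rank of the bottleneck rows.

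Theorem 2 comes from a process limit that holds for all weights. Put
$$B=\operatorname{diag}\Big(\frac{\nu_i\mathbb ES_i^2}{2\kappa_i}\Big),\qquad D=\operatorname{diag}\Big(\frac{\rho_i}{\kappa_i}\Big).$$
Give $\mathcal E$ the inner product $\langle y,z\rangle=y\cdot Bz$, with norm $\|\cdot\|$. Define $\Pi:\mathbb R^I\to\mathcal E$ and $g\in\mathcal E$ by
$$\langle\Pi w,y\rangle=w\cdot y,\qquad\langle g,y\rangle=\ell(y)\qquad(y\in\mathcal E).$$
Note that $\Pi By=y$ on $\mathcal E$. Let $\mathcal Y^*=\{z\in\mathcal E:\langle z,y\rangle\ge0\text{ for all }y\in\mathcal Y\}$.

Let $\beta_i$ be independent driftless Brownian motions with variances $\nu_i\mathbb ES_i^2$. Normally reflected Brownian motion in $\mathcal Y$ is the solution of
$$Y(t)=Y(0)+\Pi\beta(t)-gt+k(t)\in\mathcal Y,\qquad\int\langle Y,dk\rangle=0,\tag{3}$$
where $Y(0)$ is independent of $\beta$, and $k$ is continuous, starts at $0$ and has increments in $\mathcal Y^*$.

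**Theorem 3 (diffusion limit).** For all weights $\kappa$, equation (3) has a unique stationary law. If $Y(\cdot)$ is the stationary solution, then
$$\varepsilon N^\varepsilon(\cdot/\varepsilon^2)\Rightarrow DY(\cdot)$$
in the Skorokhod topology, and $\varepsilon\,\mathbb EN^\varepsilon(0)\to D\,\mathbb EY(0)$.

## 2. Previous work and what is new

**Heavy traffic.** Kang, Kelly, Lee and Williams [9] obtained the diffusion limit and its product form for exponential sizes and finite mixtures of exponentials. They assumed that $A$ has full row rank and that each resource carries local traffic. At the end of their Section 5.4 they conjectured the extension to general size distributions.

Ye and Yao [23] removed the local traffic assumption. They allow general sizes, but with first-come-first-served service within each route, which is a different model. Shah, Tsitsiklis and Zhong [18] proved convergence of stationary laws for exponential sizes.

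The best previous results known to me are those of Vlasiou, Zhang and Zwart [20] and Wang, Maguluri, Srikant and Ying [22]. Together they give the product-form limit for a class of phase-type distributions when $A$ has full row rank. Density of that class does not yield the general case, since the approximation would have to be uniform in $\varepsilon$.

For general sizes, network results had reached the level of the critical fluid model (Gromoll and Williams [8], Fu and Williams [6]). Diffusion limits were known for a single processor-sharing queue [7, 12]. Kelly, Massoulié and Walton [10] showed that the product form can fail without full rank.

Theorems 2 and 3 cover every distribution with finite variance, which is the condition for the coefficients of (3) to be finite. They also cover every topology, including the multi-path networks of [9, Section 5.5].

**Stability.** The problem for general sizes is posed in [8, 9, 21]. Stability was known for exponential sizes [1, 4], and for phase-type sizes under proportional fairness [14]. Bramson [3] treated max–min fairness for sizes with a finite moment of order greater than two.

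Paganini, Tang, Ferragut and Andrew [17] and Fu and Williams [5] proved stability of the $\alpha$-fair *fluid* model. In [17], the passage to the stochastic model rests on Lee [13] and requires a light-tail condition. Theorem 1 needs only finite means. Its Lyapunov function is that of [17]. The new point is that this function satisfies an exact inequality on the stochastic model, so no fluid limit is needed.

**Method for Theorems 2 and 3.** As in Bramson [2], we prove state space collapse on time windows of fluid length. As in Kelly and Williams [11], we combine a Lyapunov function with monotonicity of the workload. There are three new ingredients:

- an energy defined on the past prices, read in each route's own service clock (Section 6);
- a law of large numbers that is uniform over all possible clocks (Section 7);
- a maximal-function argument that gives steady-state tightness from second moments alone (Section 9).

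**What is not proved.** For sizes of infinite variance we obtain Theorem 1, but not the limit law. We do not address the diffusion conjecture of [9] for $\alpha\ne1$.

Below, $K$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise they depend only on the fixed model data, and not on $\varepsilon$.

## 3. Proof of Theorem 1

Put $s_i=((A'p)_i/\kappa_i)^{1/\alpha}$. By (1), $n_i=\Lambda_is_i$, so each document on route $i$ is served at rate $1/s_i$. Also, for every $x\in\mathbb R^I$,
$$\sum_i\kappa_is_i^\alpha(x_i-\Lambda_i)=p\cdot(Ax-C).\tag{4}$$

Let $Z_i(x)$ be the number of documents on route $i$ with residual size greater than $x$. Given parameters $\hat\nu_i,\theta_i>0$, put $\hat\rho_i=\hat\nu_i\mathbb ES_i$ and
$$\omega_i(x)=\theta_i+\hat\nu_i\int_x^\infty\bar G_i(v)\,dv,\qquad V_i=\frac1{\alpha+1}\int_0^\infty\frac{Z_i(x)^{\alpha+1}}{\omega_i(x)^\alpha}\,dx.$$
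The function $V_i$ is finite in every state and does not jump at departures.

**Lemma 4.** Between arrivals, for almost every time,
$$\dot V_i+\hat\nu_i\int_0^\infty\bar G_i\Big(\frac{Z_i}{\omega_i}\Big)^\alpha dx\le s_i^\alpha\Big(\hat\rho_i+\frac{\alpha\theta_i}{\alpha+1}-\Lambda_i\Big).$$

*Proof.* Drop the index $i$ and put $h=Z/\omega$. If $n=0$, the left side is zero and $\Lambda=0$, so the inequality holds.

Otherwise let $x_1\ge\dots\ge x_n$ be the residual sizes. Then
$$(\alpha+1)V=\sum_{a=1}^n\big(a^{\alpha+1}-(a-1)^{\alpha+1}\big)\int_0^{x_a}\omega^{-\alpha}\,dx.$$
Each $x_a$ decreases at rate $1/s$, and
$$\omega(x_a)^{-\alpha}=\omega(0)^{-\alpha}+\alpha\hat\nu\int_0^{x_a}\bar G\,\omega^{-\alpha-1}\,dx.$$
Telescoping the sum gives
$$\dot V=-\frac1{(\alpha+1)s}\Big[(\hat\rho+\theta)h(0)^{\alpha+1}+\alpha\hat\nu\int_0^\infty\bar G\,h^{\alpha+1}dx\Big].$$
Young's inequality gives
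$$h^\alpha-\frac{\alpha h^{\alpha+1}}{(\alpha+1)s}\le\frac{s^\alpha}{\alpha+1},\qquad-\frac{h(0)^{\alpha+1}}{(\alpha+1)s}\le\frac{\alpha s^\alpha}{\alpha+1}-s^{\alpha-1}h(0).$$
Integrate the first against $\hat\nu\bar G\,dx$, multiply the second by $\hat\rho+\theta$, and add. Since $(\hat\rho+\theta)h(0)=n=\Lambda s$, the lemma follows. ∎

### Part (a)

Say that a nonnegative function $W$ of the state has *drift at most* $\phi$ if two conditions hold. Between arrivals, $W$ is absolutely continuous with derivative at most $\phi$. At each arrival, its conditional expected jump is nonpositive. If $\phi$ is bounded above, then $W(t)-\int_0^t\phi$ is a supermartingale, by stopping at the arrival epochs and using Fatou's lemma.

*Step 1: controlling the number of documents.* Choose $\nu_i<\lambda_i<\hat\nu_i$ and $\theta_i>0$ with $A(\hat\rho+\theta)<C$. Choose $u_0$ with $\lambda_i\mathbb E[\xi_i\wedge u_0]>1$ for all $i$. For $a\ge1$ put
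$$f_i(u)=\lambda_i(u_0-u)^+,\qquad\Delta_i=\int_0^\infty\bar G_i\Big(\frac{Z_i+a}{\omega_i}\Big)^\alpha dx.$$

An arrival on route $i$ increases $V_i$ by at most $\Delta_i$ in mean, and multiplies $\Delta_i$ by at most $(1+1/a)^\alpha$. So the expected jump of $V_i+f_i(u_i)\Delta_i$ is at most
$$\Delta_i\big[1+(1+1/a)^\alpha\,\mathbb Ef_i(\xi_i)-f_i(0)\big].$$
Since $f_i(0)-\mathbb Ef_i(\xi_i)>1$, we can fix $a$ so large that this is nonpositive.

Between arrivals $\Delta_i$ is nonincreasing. Hence the derivative of $f_i(u_i)\Delta_i$ is at most
$$\lambda_i\Delta_i\le\hat\nu_i\int_0^\infty\bar G_i\,(Z_i/\omega_i)^\alpha\,dx+K.$$
By Lemma 4 and (4), the function
$$W=\sum_i\kappa_i\big(V_i+f_i(u_i)\Delta_i\big)$$
has drift at most $K-c|p|$. Feasible allocations are bounded, so (1) gives $|n|^\alpha\le K|p|$. Thus $W$ has drift at most $K_1-c_1|N|^\alpha$ for some $K_1,c_1>0$.

*Step 2: controlling the residual times.* For $R>0$ put $e_i=\mathbb E(S_i-R)^++\mathbb E(\xi_i-R)^+$ and
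$$U=\sum_i\Big[\int_R^\infty Z_i(x)\,dx+(u_i-R)^++e_if_i(u_i)\Big].$$
With the convention $0/0=0$, this has drift at most
$$\sum_i\big[\lambda_ie_i-Z_i(R)/s_i-\mathbf 1\{u_i>R\}\big].$$

Choose $n_0$ with $c_1n_0^\alpha\ge K_1+2$. Let $\bar s\ge1$ bound all the $s_i$ on $\{|n|\le n_0\}$, and put $\gamma=(K_1+2)\bar s$. Take $R$ so large that $\gamma\sum_i\lambda_ie_i\le1$. Then $W+\gamma U$ has drift at most $K_1+1$ everywhere, and at most $-1$ outside the closed set
$$F=\{|N|\le n_0,\ \text{all residual sizes}\le R,\ \text{all }u_i\le R\}.$$
It is also bounded on $F$. So $F$ is reached in finite mean time from every state. Moreover, the first visit to $F$ after time $1$ has bounded mean over starting points in $F$.

These two properties imply positive Harris recurrence if $F$ is petite. This is the criterion of Meyn and Tweedie; see [3, Section 2], where the state space is also described.

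*Step 3: $F$ is petite.* This is the standard argument. Since $\xi_i$ is spread out, some convolution power of its law, say the $k_i$-th, dominates a multiple of Lebesgue measure on an interval of length $R+1$. So, uniformly over starting points in $F$, the law of the $(k_i+1)$-th arrival epoch on route $i$ dominates a multiple of Lebesgue measure on a fixed unit interval.

Require in addition that the sizes of these $k_i+1$ documents be at most a fixed large number, and that the next interarrival time on each route exceed $t_1$. For $t_1$ large, the network is then empty at time $t_1$. The laws at time $t_1$ from all starting points in $F$ therefore dominate one nonzero measure, so $F$ is petite.

Finally, Step 1 gives $\limsup_{t\to\infty}t^{-1}\int_0^t\mathbb E|N|^\alpha\le K_1/c_1$. The ergodic theorem and Fatou's lemma give the same bound in steady state.

### Part (b)

With Poisson arrivals the residual sizes alone form a Markov process. Take $\hat\nu=\nu$ and $\theta=\varepsilon\rho$. Arrivals increase $V_i$ at mean rate
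$$\nu_i\int_0^\infty\bar G_i\,\frac{Z_i+1/2}{\omega_i}\,dx=\nu_i\int_0^\infty\bar G_i\frac{Z_i}{\omega_i}\,dx+\frac12\log(1+1/\varepsilon).$$
By (2),
$$p\cdot\big((1+\varepsilon/2)A\rho-C\big)\le-\frac\varepsilon2\sum_i\kappa_iN_i.$$
So by Lemma 4 and (4), the generator applied to $\sum_i\kappa_iV_i$ is at most
$$-\frac\varepsilon2\sum_i\kappa_iN_i+\frac12\log(1+1/\varepsilon)\sum_i\kappa_i.$$
Start from the empty state and take time averages as before. ∎

## 4. Normal reflection in the price cone

From now on we work in the heavy-traffic setting. Since all $\delta_j>0$,
$$\ell(y)\ge c_\ell\|y\|\quad(y\in\mathcal Y)$$
for some $c_\ell>0$.

Let $x:[0,\tau]\to\mathcal E$ be bounded and measurable. Call $y$ an *$\eta$-solution* for the input $x$ if:

- $y=x+k$ takes values in $\mathcal Y$;
- $k$ is continuous, starts at $0$ and has increments in $\mathcal Y^*$;
- $\int_0^\tau\langle y,dk\rangle\le\eta^2$.

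Let $e$ be an interior point of $\mathcal Y$ in $\mathcal E$. Then $\|z\|\le K\langle e,z\rangle$ on $\mathcal Y^*$. So the total variation of $k$ on $[0,t]$ is at most $K\|k(t)\|$.

By Tanaka's theorem on the Skorokhod problem in convex domains [19], every continuous $x$ with $x(0)\in\mathcal Y$ has a unique $0$-solution $\Gamma(x)$. The next estimate is a variant of his. It shows in particular that $\Gamma$ is continuous.

**Lemma 5.** Let $y,\tilde y$ be $\eta$-solutions for $x,\tilde x$. Suppose $\sup\|x\|\le a$, $\sup\|\tilde x\|\le a$ and $\sup\|x-\tilde x\|\le\eta\le a$. Then
$$\sup\|y\|\le Ka,\qquad\sup\|y-\tilde y\|\le K\sqrt{a\eta},$$
with $K$ independent of $\tau$.

*Proof.* We have
$$\tfrac12\|k(t)\|^2=\int_0^t\langle y-x,dk\rangle\le\eta^2+Ka\|k(t)\|.$$
So $k$ has total variation at most $Ka$, and the same holds for $\tilde k$. Since $\langle y,d\tilde k\rangle\ge0$ and $\langle\tilde y,dk\rangle\ge0$,
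$$\tfrac12\|k(t)-\tilde k(t)\|^2=\int_0^t\langle y-\tilde y-(x-\tilde x),\,dk-d\tilde k\rangle\le2\eta^2+Ka\eta.\qquad∎$$

For the input $x(t)=y_0-gt$ with $y_0\in\mathcal Y$, the solution satisfies $\frac12d\|y\|^2=-\ell(y)\,dt\le-c_\ell\|y\|\,dt$. Hence
$$\Gamma(y_0-g\,\cdot)(t)=0\qquad\text{for }t\ge\|y_0\|/c_\ell.\tag{5}$$

**Lemma 6.** Equation (3) has at most one stationary law. If $\kappa\equiv1$, the law $\mu$ with density proportional to $e^{-\ell}\mathbf 1_{\mathcal Y}$ is stationary.

*Proof of uniqueness.* Drive two stationary solutions $Y,\tilde Y$ by the same $\beta$. Then
$$d\|Y-\tilde Y\|^2=2\langle Y-\tilde Y,dk-d\tilde k\rangle\le0.$$
Fix $\eta>0$. Choose $a$ so that $\mathbb P(\|Y(t)\|\vee\|\tilde Y(t)\|>a)\le\eta$ for all $t$, and put $t_0=a/c_\ell$.

Suppose both norms are at most $a$ at time $t$. By (5) and Lemma 5, both are at most $\eta/2$ at time $t+t_0$, provided $\beta$ oscillates little enough on $[t,t+t_0]$. That event is independent of the past and has a probability $\varpi>0$ not depending on $t$.

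Thus the nonincreasing function $\pi_t=\mathbb P(\|Y(t)-\tilde Y(t)\|>\eta)$ satisfies $\pi_{t+t_0}\le\pi_t-\varpi(\pi_t-\eta)$, so $\lim\pi_t\le\eta$. As $\eta$ is arbitrary, the two stationary laws agree.

*Proof of invariance.* This is the classical penalization argument. If $\kappa\equiv1$, then $\langle\Pi\beta(1),y\rangle$ has variance $\sum_i\nu_i\mathbb ES_i^2\,y_i^2=2\|y\|^2$. So $\Pi\beta$ is $\sqrt2$ times a standard Brownian motion in $\mathcal E$.

Let $y^+$ be the point of $\mathcal Y$ nearest to $y$, and put $\operatorname{dist}(y)=\|y-y^+\|$. The vector $y^+-y$ lies in $\mathcal Y^*$, is orthogonal to $y^+$, and is a 1-Lipschitz function of $y$. For $a\ge1$, the gradient diffusion
$$dY^a=\Pi\,d\beta-g\,dt+a\big((Y^a)^+-Y^a\big)\,dt$$
has a stationary density proportional to $\exp(-\ell-\frac a2\operatorname{dist}^2)$. Start it in this law, which converges to $\mu$ as $a\to\infty$ by dominated convergence.

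Let $x^a(t)=Y^a(0)+\Pi\beta(t)-gt$, and let $\Omega_a$ be its modulus of continuity at scale $1/a$ on $[0,\tau+1]$. On $[u,u+1/a]$, the path $z(t)=Y^a(t)-x^a(t)+x^a(u)$ satisfies $\|\dot z-a(z^+-z)\|\le a\Omega_a$. Therefore
$$\operatorname{dist}(Y^a(t))\le e^{-a(t-u)}\operatorname{dist}(Y^a(u))+2\Omega_a$$
on that interval. Iterating gives
$$\sup_{[0,\tau]}\operatorname{dist}(Y^a)\le\operatorname{dist}(Y^a(0))+6\Omega_a,$$
which tends to $0$ in probability.

Now $(Y^a)^+$ is a $0$-solution for the input $x^a+(Y^a)^+-Y^a$. By Lemma 5 it converges in law to the solution of (3) started from $\mu$. Its one-dimensional laws converge to $\mu$, so $\mu$ is stationary. ∎

The second moments enter (3) only through the inner product when $\kappa\equiv1$. The law $\mu$ does not depend on the inner product, and this is the source of the insensitivity.

## 5. Service clocks

We drop the superscript $\varepsilon$ from processes and extend the stationary network to all $t\in\mathbb R$. The documents of route $i$ are the points $(u,S)$, arrival time and size, of a Poisson process $\mathcal P_i$. Using the limiting rates $\nu_i$, put
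$$m_i(x)=\nu_i\bar G_i(x),\qquad r_i(x)=\int_x^\infty m_i(v)\,dv.$$
Then $\int_0^\infty m_i=\rho_i$ and $\int_0^\infty r_i=\kappa_iB_{ii}$. The functions $m_i$ and $r_i$ are positive on the same set.

Choose $s_0>0$ so that $\Lambda_i\le1/s_0$ for every feasible $\Lambda$. Write $p(t)=p(N(t))$ and define
$$s_i(t)=\max\{(A'p(t))_i/\kappa_i,\ s_0\},\qquad\sigma_i(u,t)=\int_u^t\frac{dv}{s_i(v)}.$$
The floor $s_0$ matters only when route $i$ is empty. So a document $(u,S)$ with $u\le t$ has residual size $(S-\sigma_i(u,t))^+$ at time $t$. By (2), there is a constant $c_0$ with
$$s_i(t)\le c_0(1+|N(t)|).\tag{6}$$

Put $b=1/\varepsilon$. The flow counts and the truncated workloads are
$$N_i(t)=\sum_{(u,S)\in\mathcal P_i,\ u\le t}\mathbf 1\{S>\sigma_i(u,t)\},\qquad w_i(t)=\sum_{(u,S)\in\mathcal P_i,\ u\le t}b\wedge(S-\sigma_i(u,t))^+.\tag{7}$$

For a price vector $p$, let $y(p)\in\mathcal Y$ be given by $y_i(p)=\sum_{j\in\mathcal J}A_{ji}p_j$. Write $y(t)=y(p(t))$.

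### The workload equation

Let $\bar\rho_i^\varepsilon=\nu_i^\varepsilon\mathbb E[S_i\wedge b]$. Since $\mathbb E(S_i-b)^+\le\varepsilon\,\mathbb E[S_i^2;S_i>b]$, we have $\bar\rho^\varepsilon=\rho^\varepsilon+o(\varepsilon)$. Hence
$$g^\varepsilon:=\varepsilon^{-1}\Pi(\rho-\bar\rho^\varepsilon)\to g.$$

Define the centred input $X$ by $X(0)=0$ and
$$X_i(t)-X_i(v)=\sum_{(u,S)\in\mathcal P_i,\ v<u\le t}(S\wedge b)-(t-v)\bar\rho_i^\varepsilon\qquad(v\le t).$$
Let $Z_i(b,t)$ count the documents on route $i$ with residual size above $b$, and put $\zeta_i(t)=Z_i(b,t)/s_i(t)$. Between arrivals, $\dot w=-\Lambda+\zeta$. Therefore
$$\Pi w(t)=\Pi w(0)+\Pi X(t)-\varepsilon g^\varepsilon t+k(t),\qquad k(t)=\int_0^t\Pi(\rho-\Lambda+\zeta)\,dv.\tag{8}$$

For $z=A'q\in\mathcal Y$, with $q\ge0$ supported on $\mathcal J$,
$$\langle\dot k,z\rangle=q\cdot(C-A\Lambda)+\zeta\cdot z\ge0.$$
For $z=y(t)$, the first term vanishes by (1), and $y_i\le\kappa_is_i$. Thus
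$$\dot k\in\mathcal Y^*,\qquad\langle y(t),\dot k(t)\rangle\le\sum_i\kappa_iZ_i(b,t).\tag{9}$$

### A maximal function

We measure the congestion inherited from the past by
$$H(t)=\max_i\ \sup_{u<t}\frac{t-u}{\sigma_i(u,t)}.$$
The harmonic mean is at most the power mean of order $1/2$. So by (6),
$$H(t)\le\sup_{u<t}\Big(\frac1{t-u}\int_u^t\sqrt{c_0(1+|N(v)|)}\,dv\Big)^2.$$
The maximal ergodic inequality in $L^2$, whose constant is $2$, gives
$$\mathbb EH(t)\le4c_0\big(1+\mathbb E|N(0)|\big).\tag{10}$$
The right side is finite by Theorem 1.

## 6. A deterministic collapse lemma

This section is deterministic. It will be applied to the network after rescaling time and space.

Let $1\le M_0\le M_1$, $\eta>0$ and $T\ge0$. An *$(M_0,M_1,\eta)$-path of length $T$* consists of piecewise constant functions $s_i:(-\infty,T]\to(0,\infty)$, with clocks $\sigma_i(u,t)=\int_u^tdv/s_i(v)$, and nonnegative measurable vector functions $n,w,p$ on $[0,T]$, satisfying the following for all $i$.

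**(P1)** For $t\in[0,T]$, $p(t)$ is a price vector for $n(t)$ in the sense of (1), and $|\kappa_is_i(t)-(A'p(t))_i|\le\eta$.

**(P2)** $\sigma_i(u,0)\ge|u|/M_0$ for $u\le0$, and $s_i\le M_1$ on $[0,T)$.

**(P3)** For $t\in[0,T]$,
$$\Big|n_i(t)-\int_{-\infty}^tm_i(\sigma_i(u,t))\,du\Big|\le\eta,\qquad\Big|w_i(t)-\int_{-\infty}^tr_i(\sigma_i(u,t))\,du\Big|\le\eta.$$

**(P4)** $z\cdot(w(t)-w(u))\ge-\eta|z|$ for $z\in\mathcal Y$ and $0\le u\le t\le T$.

**Lemma 7.**

**(a)** If $\eta\le1$ and $\eta T\le1$, then every such path satisfies
$$|w(T)|\le K\sqrt{M_0M_1},\qquad c_0|n(T)|\le K\sqrt{M_0M_1}+M_1/4,$$
with $K$ independent of $M_0,M_1,\eta,T$.

**(b)** For every $M_1\ge1$ and $\gamma>0$ there is $T\ge1$ such that every $(M_1,M_1,T^{-2})$-path of length $T$ satisfies
$$|w(T)-By(p(T))|+|n(T)-Dy(p(T))|\le\gamma.$$

*Proof.* We first define the energy. Let $\varphi_i(t,x)$ be the value that $s_i$ had $x$ units of service before time $t$. That is, $\varphi_i(t,x)=s_i(u)$ if $x=\sigma_i(u,t)$ with $u\in[0,t)$, and $\varphi_i(t,x)=0$ if $x>\sigma_i(0,t)$. Then $0\le\varphi_i\le M_1$.

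By the substitution $x=\sigma_i(u,t)$, the parts of the integrals in (P3) that come from $u\in[0,t]$ are
$$\tilde n_i(t)=\int_0^\infty m_i\varphi_i\,dx,\qquad\tilde w_i(t)=\int_0^\infty r_i\varphi_i\,dx.$$
For $u\le0$ we have $\sigma_i(u,t)\ge|u|/M_0+t/M_1$. Hence
$$|n_i-\tilde n_i|\le\eta+M_0\,r_i(t/M_1),\qquad|w_i-\tilde w_i|\le\eta+M_0\int_{t/M_1}^\infty r_i\,dx.\tag{11}$$

The energy is
$$\Phi(t)=\frac12\sum_i\kappa_i\int_0^\infty r_i\varphi_i^2\,dx=\frac12\sum_i\kappa_i\int_0^tr_i(\sigma_i(u,t))\,s_i(u)\,du.$$
The second expression shows that $\Phi$ is absolutely continuous, with $\Phi(0)=0$. Differentiating it and completing the square,
$$\begin{aligned}\dot\Phi&=\frac12\sum_i\kappa_i\Big[\rho_is_i-\frac1{s_i}\int m_i\varphi_i^2\,dx\Big]\\&=\sum_i\kappa_i\Big[\rho_is_i-\tilde n_i-\frac1{2s_i}\int m_i(\varphi_i-s_i)^2\,dx\Big].\end{aligned}$$

Put $d=C-A\rho\ge0$, so that $d_j>0$ exactly when $j\notin\mathcal J$. By (P1), (2) and (11),
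$$\dot\Phi\le-\Psi+M_0\sum_i\kappa_ir_i(t/M_1)+K\eta,\tag{12}$$
where
$$\Psi=d\cdot p+\frac1{2M_1}\sum_i\kappa_i\int m_i(\varphi_i-s_i)^2\,dx\ \ge0.$$

*Proof of (a).* Since each $r_i$ is integrable, (12) gives
$$\Phi(T)+\int_0^T\Psi\,dt\le KM_0M_1.\tag{13}$$
By Cauchy–Schwarz, $|\tilde w(T)|\le K\sqrt{M_0M_1}$. Choose $x_i$ with $0<r_i(x_i)\le1/(4c_0I)$. Splitting the integral for $\tilde n_i$ at $x_i$ gives
$$\tilde n_i\le\frac{\nu_i}{r_i(x_i)}\tilde w_i+r_i(x_i)M_1.$$
Together with (11), this proves (a).

*Proof of (b).* Take any sequence of $(M_1,M_1,T^{-2})$-paths with lengths $T\to\infty$. It suffices to show that the expression in (b) tends to zero along a subsequence. By (P2), (P3) and (2), the functions $n,w,p$ are uniformly bounded.

*Step 1: the path comes close to equilibrium.* By (13) there are times $u\in[T/2,T)$ with $\Psi(u)\to0$. Pass to a subsequence along which $y(p(u))\to z\in\mathcal Y$. Since $d\cdot p(u)\to0$, the prices of the non-bottlenecks tend to zero. So $s_i(u)\to z_i/\kappa_i$, and
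$$\int m_i\big(\varphi_i(u,\cdot)-z_i/\kappa_i\big)^2dx\to0.$$
The squared differences are uniformly bounded, and the finite measures $m_i\,dx$ and $r_i\,dx$ are equivalent. So the same limit holds with $r_i$ in place of $m_i$. In other words $\Phi_z(u)\to0$, where
$$\Phi_z(t)=\frac12\sum_i\kappa_i\int r_i\big(\varphi_i(t,\cdot)-z_i/\kappa_i\big)^2dx=\Phi(t)-z\cdot\tilde w(t)+\tfrac12\|z\|^2.$$

*Step 2: it stays close.* Since $u\ge T/2$, (12) gives $\Phi(T)\le\Phi(u)+o(1)$. By (P4) and (11), $z\cdot\tilde w(T)\ge z\cdot\tilde w(u)-o(1)$. Hence $\Phi_z(T)\to0$. Using the equivalence of the two measures again, together with (11),
$$w(T)\to Bz,\qquad n(T)\to Dz.$$

*Step 3: the actual prices are close.* Pass to a further subsequence along which $p(T)\to p$ and $\Lambda(n(T))\to\Lambda$. Put $v=A'p$. From (1) and (2),
$$\rho_iz_i=\Lambda_iv_i,\qquad\rho\cdot v+d\cdot p=\rho\cdot z.$$
In particular, $v_i=0$ implies $z_i=0$. Also $\Lambda\cdot z\le\rho\cdot z$, because $A\Lambda\le C$ and $z\in\mathcal Y$. Therefore
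$$\sum_{i:v_i>0}\frac{\rho_i(v_i-z_i)^2}{v_i}=\rho\cdot v-2\rho\cdot z+\Lambda\cdot z\le-d\cdot p.$$
It follows that $v=z$ and $d\cdot p=0$. So $y(p(T))\to z$, which proves (b). ∎

## 7. A law of large numbers uniform over clocks

The clocks in (7) depend on the input. We handle this by proving a law of large numbers for all clocks at once. We need it at every spatial scale $L\ge1/\varepsilon$.

**Lemma 8.** Fix $M_1,\tau,T,\eta>0$. For $L\ge1/\varepsilon$, let $\mathcal I=[-TL,\tau L/\varepsilon]$. There are events $\mathcal G_{\varepsilon,L}$ with
$$\lim_{\varepsilon\to0}\ \sup_{L\ge1/\varepsilon}(\varepsilon L)^2\,\mathbb P(\mathcal G_{\varepsilon,L}^c)=0\tag{14}$$
on which the following hold for all $i$ and all $t\in\mathcal I$.

**(G1)** For every nonincreasing $f:(-\infty,t]\to[0,\infty)$ with $f(u)\ge(t-u)/(M_1L)$,
$$\Big|\sum_{(u,S)\in\mathcal P_i,\,u\le t}\mathbf 1\{S>f(u)\}-\int_{-\infty}^tm_i(f(u))\,du\Big|\le\eta L,$$
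$$\Big|\sum_{(u,S)\in\mathcal P_i,\,u\le t}b\wedge(S-f(u))^+-\int_{-\infty}^tr_i(f(u))\,du\Big|\le\eta L.$$

**(G2)** At most $\eta\varepsilon L$ points of $\mathcal P_i$ have $S>b$ and $0\le t-u<M_1LS$.

**(G3)** $|X(t)-X(u)|\le\eta L$ for all $u\in\mathcal I$ with $|t-u|\le TL$.

*Proof.* Treat one route at a time and drop its index. Put $e_R=\mathbb E[S^2;S>R]$, which tends to $0$ as $R\to\infty$. In this proof $K$ may depend on $M_1,\tau,T,\eta$, but not on $R$, $L$ or $\varepsilon$.

If $P$ is Poisson with mean $\lambda$, then
$$\mathbb E\big[((P-2\lambda)^+)^3\big]\le5\lambda.\tag{15}$$
For $\lambda\le1$ this follows from $\mathbb EP^3\le5\lambda$. For $\lambda\ge1$, the left side is at most $\mathbb E(P-\lambda)^4/\lambda\le4\lambda$.

*Proof of (G2).* The number of points counted in (G2) for at least one $t\in\mathcal I$ is Poisson. Its mean is at most
$$\nu^\varepsilon\,\mathbb E\big[TL+\tau L/\varepsilon+M_1LS;\ S>b\big]\le K\varepsilon L\,e_b.$$
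By (15), for small $\varepsilon$ this number exceeds $\eta\varepsilon L$ with probability at most $Ke_b(\varepsilon L)^{-2}$.

*Proof of (G3).* Doob's inequality and the fourth moment of a compound Poisson process give
$$\mathbb E\sup_{0\le v\le t}|X(v)|^4\le K\big(t^2+t\,\mathbb E(S\wedge b)^4\big).\tag{16}$$
By dominated convergence, $\mathbb E(S\wedge b)^4=o(\varepsilon^{-2})$. Cover $\mathcal I$ by $K/\varepsilon$ intervals of length $TL$. Then (G3) fails with probability at most
$$\frac K\varepsilon\cdot\frac{L^2+L\,o(\varepsilon^{-2})}{L^4}=o(1)(\varepsilon L)^{-2}.$$

*Proof of (G1).* As $\eta$ is arbitrary, it is enough to obtain the error $5\eta L$. Let $R\ge1$ be a large power of $2$, and take $\varepsilon$ so small that $b>R$. Only points with $t-u<M_1LS$ contribute to the sums. A point with $S>R$ contributes at most $S\wedge b$ to either sum. We treat three ranges of sizes.

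*Sizes above $b$.* By (G2), these contribute at most $b\cdot\eta\varepsilon L=\eta L$.

*Sizes in $(R,b]$.* For $R\le2^l<b$, let $\pi_l=\mathbb P(2^l<S\le2^{l+1})$. Then $\sum_l4^l\pi_l\le e_R$. Divide time into blocks of length $M_1L2^{l+1}$. At most $K/(\varepsilon2^l)$ blocks are relevant to $\mathcal I$.

The number $P_{l,a}$ of points of size class $l$ in block $a$ is Poisson with mean $\lambda_l\le KL2^l\pi_l$. At any time $t$, the contributing points of class $l$ lie in two blocks. So all classes together contribute at most
$$\sum_l2^{l+2}\max_aP_{l,a}\le KLe_R+\Theta,\qquad\Theta=\sum_l2^{l+2}\max_a(P_{l,a}-2\lambda_l)^+.$$
By (15) and Minkowski's inequality,
$$(\mathbb E\Theta^3)^{1/3}\le K\sum_l2^l\Big(\frac{L\pi_l}\varepsilon\Big)^{1/3}\le K\Big(\frac{Le_R}\varepsilon\Big)^{1/3}\sum_{R\le2^l<b}2^{l/3}\le K\Big(\frac{Le_R}{\varepsilon^2}\Big)^{1/3}.$$
For large $R$, these sizes therefore contribute at most $2\eta L$, except with probability $Ke_R(\varepsilon L)^{-2}$.

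*Sizes at most $R$.* Put $m^R(x)=\nu\,\mathbb P(x<S\le R)$ and $r^R(x)=\int_x^\infty m^R$. The functions $m-m^R$ and $r-r^R$ are nonnegative and nonincreasing, with integrals at most $\nu e_R$. So replacing $m,r$ by $m^R,r^R$ changes the integrals in (G1) by at most $M_1L\nu e_R$. This is at most $\eta L$ for large $R$.

Fix $\gamma>0$. Consider the event that
$$\big|\#\{(u,S)\in\mathcal P:\ v<u\le v',\ x<S\le R\}-(v'-v)m^R(x)\big|\le\gamma L\tag{17}$$
for all $x\ge0$ and all intervals $(v,v']\subset[-(T+M_1R)L,\tau L/\varepsilon]$ of length at most $M_1RL$.

To estimate its probability, bracket the size intervals $(x,R]$ by finitely many, as in the Glivenko–Cantelli theorem. Round $v,v'$ to a grid whose mesh is a small multiple of $L$. This reduces (17) to $O(1/\varepsilon)=O(L)$ statements, each saying that a Poisson variable of mean $O(L)$ lies within a fixed multiple of $L$ of its mean. By Chernoff's bound and $\nu^\varepsilon\to\nu$, for small $\varepsilon$ the event fails with probability at most $K'Le^{-c'L}$. Here $K',c'$ depend also on $R$ and $\gamma$. Since $L\ge1/\varepsilon$, this probability is $o(1)(\varepsilon L)^{-2}$ uniformly in $L$.

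On the event (17), split $(t-M_1RL,t]$ into $h$ equal pieces, and bound $f$ on each piece by its values at the endpoints. The function $u\mapsto m^R(x+f(u))$ is monotone and bounded by $\nu$. So for every $x\ge0$,
$$\Big|\#\{(u,S)\in\mathcal P:u\le t,\ x+f(u)<S\le R\}-\int_{-\infty}^tm^R(x+f(u))\,du\Big|\le h\gamma L+\frac{\nu M_1RL}h.$$
Choose $h$, and then $\gamma$, so that the right side is at most $\eta L/R$. Taking $x=0$ handles the first sum in (G1). Integrating over $x\in[0,R]$ handles the second.

Altogether, (G1) with error $5\eta L$ holds outside an event of probability $(Ke_R+o(1))(\varepsilon L)^{-2}$. Letting $R\to\infty$ sufficiently slowly as $\varepsilon\to0$ gives (14). ∎

## 8. Pathwise approximation at every scale

For $L\ge1/\varepsilon$ and $t\ge0$, put
$$\hat N(t)=\frac{N(tL/\varepsilon)}L,\qquad\hat y(t)=\frac{y(tL/\varepsilon)}L,\qquad\hat X(t)=\frac{X(tL/\varepsilon)}L,$$
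and
$$\hat x(t)=\hat y(0)+\Pi\hat X(t)-gt.$$
The choice $L=1/\varepsilon$ is the diffusion scaling. Larger values of $L$ will control the tail of the stationary law.

**Proposition 9.** There are constants $K$ and $M_*$ with the following property. Let $M\ge M_*$ and $\eta\in(0,1)$. Then there are $T\ge1$ and events $\mathcal G_{\varepsilon,L}$ satisfying (14) such that, for all small $\varepsilon$ and all $L\ge1/\varepsilon$, on the event
$$\mathcal G_{\varepsilon,L}\cap\{H(-TL)\le ML\}\cap\Big\{\sup_{[0,M^4]}|\hat X|\le M^3\Big\}\tag{18}$$
we have:

1. $\|\hat y(0)\|\le KM^3$;
2. $|\hat N-D\hat y|\le\eta$ on $[0,M^4]$;
3. on $[0,M^4]$, $\hat y$ is an $\eta$-solution for an input within uniform distance $K\eta$ of $\hat x$.

*Proof.* Put $M_1=M^5$ and $\tau=M^4$. Take $T$ from Lemma 7(b) with $\gamma=\eta$. Choose $\eta_1\le T^{-2}$ with $\eta_1\tau\sum_i\kappa_i\le\eta^2$. Take $\mathcal G_{\varepsilon,L}$ from Lemma 8 with tolerance $\eta_1/2$. Work on the event (18), and let
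$$t_*=\inf\{t\ge-TL:\ c_0(1+|N(t)|)>M_1L\}.$$
If $t_*$ is finite, the defining inequality holds at $t_*$, because $N$ is right-continuous and piecewise constant.

*Step 1: Lemma 7 applies up to $t_*$.* Let $t\in\mathcal I$ with $t\le t_*$. By (6) and the bound on $H(-TL)$,
$$\sigma_i(u,t)\ge\frac{t-u}{M_1L}\qquad\text{for all }u\le t.\tag{19}$$
Now divide time, and the quantities $N,w,p,s$, by $L$. This leaves the clocks and the relations (1) unchanged. Consider any window of original length at most $TL$ inside $\mathcal I\cap(-\infty,t_*]$. On it, with tolerance $\eta_1$:

- (P1) holds for small $\varepsilon$, since its error is at most $\kappa_is_0/L$;
- (P3) follows from (7), (19) and (G1), applied with $f=\sigma_i(\cdot,t)$;
- (P4) follows for small $\varepsilon$ from (8), (9) and (G3), since $\varepsilon Tg^\varepsilon\to0$.

Condition (P2) holds with $M_0=M$ if the window starts at $-TL$. By (19) it holds with $M_0=M_1$ for every such window.

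*Step 2: the initial period.* Apply Lemma 7(a), with $M_0=M$, to the window $[-TL,t]$, where $t\le t_*\wedge0$. It gives
$$c_0|N(t)|\le(KM^3+M^5/4)L.$$
For $M_*$ large, this forces $t_*>0$. The same lemma then gives $|w(0)|\le KM^3L$.

*Step 3: collapse.* For $0\le t\le t_*\wedge\tau L/\varepsilon$, apply Lemma 7(b) to the window $[t-TL,t]$. It gives
$$|w(t)-By(t)|+|N(t)-Dy(t)|\le\eta L.\tag{20}$$
At $t=0$, this proves assertion 1.

Substitute (20) into (8), using $\Pi By=y$. For small $\varepsilon$ we have $\tau\|g^\varepsilon-g\|\le\eta$. So on the same time interval,
$$\big\|y(t)-\big(y(0)+\Pi X(t)-\varepsilon gt\big)-k(t)\big\|\le K\eta L.$$
By (19) and (G2), $Z_i(b,t)\le\eta_1\varepsilon L$ there. So (9) gives
$$\int_0^{t_*\wedge\tau L/\varepsilon}\langle y,dk\rangle\le\frac{\tau L}\varepsilon\,\eta_1\varepsilon L\sum_i\kappa_i\le\eta^2L^2.$$
This proves assertions 2 and 3 up to the rescaled time $(\varepsilon t_*/L)\wedge\tau$, inclusive.

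*Step 4: removing the stopping time.* On $[0,\tau]$ we have $\|\hat x\|\le KM^4$. By Lemma 5 and (20),
$$c_0(1+|N(t)|)\le KM^4L\qquad\text{for }0\le t\le t_*\wedge\tau L/\varepsilon.$$
None of the constants $K$ in this proof depends on $M$ or $\eta$. So for $M_*$ large the right side is less than $M^5L$. Hence $t_*>\tau L/\varepsilon$. ∎

## 9. Proofs of Theorems 2 and 3

### Tightness and uniform integrability

Fix $M$ large, and take $\eta=\eta(M)$ small. Suppose that (18) holds and also that $\sup_{[0,M^4]}|\hat X|\le\eta$. Then $\hat y$ is an $\eta$-solution for an input within $K\eta$ of $\hat y(0)-gt$.

By (5) and assertion 1 of Proposition 9, the exact solution for the input $\hat y(0)-gt$ vanishes at time $M^4$. Lemma 5 and assertion 2 then give
$$|\hat N(M^4)|\le KM^2\sqrt\eta\le1.$$

By (16), $\sup_{[0,M^4]}|\hat X|>\eta$ has probability at most $K_M(\varepsilon L)^{-2}$, where $K_M$ depends on $M$. Write $N=N(0)$ and $H=H(0)$. By (14) and stationarity, for $\varepsilon\le\varepsilon_0(M)$,
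$$\mathbb P(|N|>L)\le\mathbb P(H>ML)+K_M(\varepsilon L)^{-2}\qquad\text{for every }L\ge1/\varepsilon.$$

Let $a\ge1$. Integrate over $L\ge a/\varepsilon$, multiply by $\varepsilon$, and use (10):
$$\mathbb E(\varepsilon|N|-a)^+\le\frac{4c_0}M\big(\varepsilon+\varepsilon\,\mathbb E|N|\big)+\frac{K_M}a.\tag{21}$$

First take $a=1$ and $M\ge8c_0$. Since $\mathbb E|N|<\infty$ by Theorem 1, the term containing it can be absorbed on the left. This gives
$$\limsup_{\varepsilon\to0}\varepsilon\,\mathbb E|N|<\infty.\tag{22}$$
Now return to (21), and let $\varepsilon\to0$, then $a\to\infty$, then $M\to\infty$. This gives
$$\lim_{a\to\infty}\limsup_{\varepsilon\to0}\mathbb E(\varepsilon|N|-a)^+=0.\tag{23}$$

### Proof of Theorem 3

Take $L=1/\varepsilon$. By (2) and (22), $\hat y(0)$ is tight. Pass to any subsequence along which it converges in law, say to $Y(0)$.

The process $\hat X$ on $[0,\infty)$ is independent of $\hat y(0)$. Its coordinates are independent centred compound Poisson processes. Their variances per unit time converge to $\nu_i\mathbb ES_i^2$, and Lindeberg's condition holds because $\mathbb ES_i^2<\infty$. So $\hat X\Rightarrow\beta$, and
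$$\hat x\Rightarrow x,\qquad x(t)=Y(0)+\Pi\beta(t)-gt,$$
with $Y(0)$ independent of $\beta$.

Let $\tilde x$ be the piecewise linear interpolation of $\hat x$ on the grid $\varepsilon\mathbb Z_+$. Since $x$ is continuous, $\tilde x-\hat x\to0$ locally uniformly in probability. Since $\Gamma$ is continuous, $\Gamma(\tilde x)\Rightarrow\Gamma(x)=:Y$.

By (10), (22), (14) and Doob's inequality, the event (18) has probability at least $1-K/M-o(1)$. By Proposition 9 and Lemma 5, with probability at least $1-K/M-o(1)$,
$$\sup_{[0,M^4]}\Big(\|\hat y-\Gamma(\tilde x)\|+|\hat N-D\hat y|\Big)\le KM^2\sqrt\eta.$$
Here $M$ is arbitrarily large and, for each $M$, $\eta$ is arbitrarily small. Therefore
$$(\hat y,\hat N)\Rightarrow(Y,DY).$$

The limit $Y$ solves (3), and it is stationary because $\hat y$ is. So (3) has a stationary law, which is unique by Lemma 6. The limit therefore does not depend on the subsequence. Convergence of the means follows from (23). ∎

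### Proof of Theorem 2

When $\kappa\equiv1$, we have $D=\operatorname{diag}(\rho)$, and Lemma 6 identifies the stationary law as $\mu$. The first assertion now follows from Theorem 3.

Suppose the bottleneck rows of $A$ are linearly independent. Then $q\mapsto A'q$ is a linear bijection from $\mathbb R_+^{\mathcal J}$ onto $\mathcal Y$. In these coordinates, $\mu$ has density $\prod_{j\in\mathcal J}\delta_je^{-\delta_jq_j}$, which is the product form. ∎
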